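\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Scr}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\capac}{cap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Es}{esc}

\title[The minimal spanning tree of a high-dimensional torus]
{The Diameter of the Minimal Spanning Tree\\ of a High-Dimensional Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
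The minimal spanning tree (MST) of a finite graph is its lightest spanning tree under independent, uniform edge weights. On the complete graph with $V$ vertices, the MST has diameter of order $V^{1/3}$ and a scaling limit of Minkowski dimension three. High-dimensional tori are expected to behave in the same way.

We prove that the MST of the $d$-dimensional torus with $V$ vertices has diameter of order $V^{1/3}$, for the nearest-neighbor torus when $d\geq 11$ and for sufficiently spread-out tori when $d>6$. We also prove that the rescaled trees are tight, and that every subsequential limit has Minkowski dimension three. We do not identify the limit.

One mechanism gives both results: at every scale, each percolation cluster of large capacity is close, in the MST, to a cluster of four times that capacity. To prove this, we compare the clusters absorbed by Prim's algorithm with clusters in separate copies of the torus, and we measure the error with escape probabilities.
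\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec intro}

Give the edges of a finite, connected graph independent labels $U_e$, uniform on $[0,1]$. The \emph{minimal spanning tree} (MST) is the spanning tree with the least sum of labels. Prim's algorithm grows it from any vertex, by repeatedly crossing the lightest edge that leaves the current set.

Besides its place in combinatorial optimization, the MST describes optimal paths and spin glass ground states in strongly disordered media \cite{NS96,JR10}. Its geometry is tied to percolation. Call an edge \emph{$p$-open} if $U_e\leq p$, and call a connected component of the $p$-open edges a \emph{$p$-cluster}. The MST contains a spanning tree of every $p$-cluster, and this tree consists of $p$-open edges.

On the complete graph, the large-scale geometry of the MST is known.

\begin{theorem}[The complete graph; \cite{ABBR09,ABGM17}]\label{complete}
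The MST of the complete graph on $V$ vertices has expected diameter of order $V^{1/3}$. With distances divided by $V^{1/3}$, it converges in distribution to a compact real tree of Minkowski dimension three.
\end{theorem}

This behavior is expected of a wide class of graphs, including high-dimensional tori; see the introduction of \cite{AS21}, which proves it for the random $3$-regular graph. On the torus, the largest critical clusters have diameter of order $V^{1/3}$ \cite{NP08,HH11}, which bounds the diameter of the MST from below. We know of no earlier matching upper bound, even at the level of exponents. The proof of Theorem~\ref{complete} follows the giant component through the slightly supercritical regime, and the corresponding theory for lattices is much less developed \cite{GHL26}. A recent preprint \cite{MSF26} shows that the minimal spanning forest of $\Z^d$ is disconnected in high dimensions. We do not use it: the diameter is determined by clusters that wind many times around the torus.

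Fix integers $d$ and $L\geq1$. For $r>2L$, let $\T=(\Z/r\Z)^d$ and $V=r^d$, and join two vertices if their $\ell^1$ distance is at most $L$. Let $p_c$ be the critical probability of the corresponding graph on $\Z^d$. We assume throughout that
\begin{equation}\label{T}
d>6\quad\text{and}\quad \PP_{p_c}^{\Z^d}(0\leftrightarrow x)\asymp(1+\|x\|)^{2-d}. \tag{T}
\end{equation}
This holds if $L=1$ and $d\geq11$ \cite{Har08,FH17}, and if $d>6$ and $L$ is large \cite{HHS03}. We denote the MST of $\T$ by $M$ and its graph distance by $d_M$. Our first main result gives the order of the diameter.

\begin{theorem}[Diameter]\label{diam}
There are constants $c,C$ such that, for all $r>2L$ and $a\geq1$,
\[
\PP\big(\diam M>aV^{1/3}\big)\leq Ce^{-a^c}
\quad\text{and}\quad
\PP\big(\diam M<a^{-1}V^{1/3}\big)\leq Ca^{-1/3}.
\]
In particular, $\EE[\diam M]\asymp V^{1/3}$.
\end{theorem}

Our second main result describes the tree at finer resolution. Let $N(\delta)$ be the least number of $d_M$-balls of radius $\delta V^{1/3}$ that cover $M$.

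\begin{theorem}[Tightness and dimension]\label{dim}
There are constants $\delta_0,C$ such that, if $V^{-1/2000}\leq\delta\leq\delta_0$, then
\begin{equation}\label{eq dim}
\PP\Big((\log\tfrac1\delta)^{-16}\leq\delta^{3}N(\delta)\leq(\log\tfrac1\delta)^{16}\Big)\geq1-C(\log\tfrac1\delta)^{-2}.
\end{equation}
The spaces $(M,V^{-1/3}d_M)$ are tight in the Gromov--Hausdorff topology. Every subsequential limit, as $r\to\infty$, is a.s.\ a compact real tree of Minkowski dimension three.
\end{theorem}

We do not prove that the limit is the tree of Theorem~\ref{complete}. That part of the prediction remains open.

To state the result behind the upper bounds, we need a notion of capacity. Consider nearest-neighbor random walk on $\T$ that is killed with probability $r^{-2}$ before each step. For $x\in A\subseteq\T$, let $\Es_A(x)$ be the probability that the walk from $x$ never returns to $A$, and let
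\[
\capac(A)=\sum_{x\in A}\Es_A(x).
\]

\begin{definition}[Hub]
Let $q_K=p_c-1/K$. A \emph{$K$-hub} is a $q_K$-cluster with capacity at least $hK^2$, where $h$ is a small constant that we fix in Lemma~\ref{nonhub}.
\end{definition}

\begin{theorem}[Every vertex is near a hub]\label{hubs}
There are constants $R_0,C$ with the following property. Let $R_0\leq R\leq V^{1/1000}$, $\log R\leq\lambda\leq R$, and $K=V^{1/3}/R$. With probability at least $1-Ce^{-\lambda}$, every vertex is within $d_M$-distance $C\lambda^5K$ of a $K$-hub.
\end{theorem}

\subsection*{A heuristic which accounts for the exponent $\frac13$ and the condition $d>6$}

The large $q_K$-clusters have about $K^2$ vertices and diameter about $K$, and there are about $V/K^3$ of them. Suppose that Prim's algorithm has absorbed one. About $K$ of its boundary edges have labels within $1/K$ of $q_K$. If the clusters behind these edges were independent, each would be large with probability about $1/K$. The algorithm should therefore reach a larger cluster along a path of length about $K$. Summing over $K=1,2,4,\dots,V^{1/3}$ gives $V^{1/3}$.

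The clusters are not independent, since each must avoid its predecessors. Our treatment of this dependence has a parallel in Calvert's proof that harmonic activation and transport is transient in high dimensions \cite{Cal21}. He shows that a point escapes a union of distant clusters almost as easily as it escapes its own cluster, so that capacities nearly add. This lets him compare the true dynamics with one in which each cluster has its own copy of the lattice. He repeats the comparison at every doubling of scale, with summable errors.

Our clusters are adjacent, so we need a substitute for distance. A set of capacity $K^2$ screens a region of radius about $K^{2/(d-2)}$ from random walk. A new cluster has, on average, about $K^{4/(d-2)}$ vertices in such a region. This is small compared with its mean size $K$ exactly when $d>6$. Capacities then nearly add on average, and that is enough. As a result, the only percolation estimates that we quote are critical or subcritical.

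Three ideas are borrowed. Joining each vertex to a sequence of ever larger clusters is the scheme of \cite{ABBR09}. Treating every boundary edge as a chance to grow is a form of sprinkling; see \cite{DERST26} for a recent use against large finite clusters. The recursion in Section~\ref{sec paths} adapts one from \cite{NP08,KN09}.

\subsection*{Organization}
Section~\ref{sec main} deduces Theorems~\ref{diam}--\ref{hubs} from three propositions. The main one, Proposition~\ref{step}, concerns a single doubling of scale, and Section~\ref{sec strat} outlines its proof. Section~\ref{sec inputs} collects estimates for capacity and for one cluster. Section~\ref{sec closed} shows that Prim's algorithm rarely needs a heavy edge, and Section~\ref{sec volume} bounds the volume that it absorbs before it finds a hub. Section~\ref{sec paths} bounds the lengths of open paths. Sections~\ref{sec step} and~\ref{sec count} complete the proofs of the propositions.

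\subsection*{Conventions and notation}
Constants are positive and depend only on $d$ and $L$. We write $f\lesssim g$ if $f\leq Cg$ for a constant $C$, and $f\asymp g$ if also $g\lesssim f$. The degree of $\T$ is $\Omega$, and $\langle x\rangle$ is one plus the distance from $0$ to $x$ in $\T$. We write $\PP$ for the law of the labels and $\PP_p$ for Bernoulli percolation on $\T$. Paths are self-avoiding. The constant $K_0$ is large, and we always assume that $K_0\leq K\leq V^{1/3}$. By \emph{Ville's inequality} we mean that a nonnegative supermartingale which starts at or below $1$ ever exceeds $e^\lambda$ with probability at most $e^{-\lambda}$.

\section{Proofs of Theorems \ref{diam}, \ref{dim}, and \ref{hubs}}\label{sec main}

This section states three propositions and derives the theorems from them. We call $(K,\lambda)$ \emph{admissible} if, for a large constant $\lambda_0$,
\begin{equation}\label{adm}
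\max\{\lambda_0,\log(V/K^3)\}\leq\lambda\leq\min\{K^{1/50},(V/K^3)^{1/2}\}.
\end{equation}

\begin{proposition}[One doubling]\label{step}
Let $(K,\lambda)$ be admissible.
\begin{enumerate}[(a)]
\item With probability at least $1-CVe^{-\lambda}$, every vertex is within $d_M$-distance $C(\lambda K^2)^{7/5}$ of a $K$-hub.
\item With probability at least $1-C(V/K^3)e^{-\lambda}$, every vertex of every $(K/2)$-hub is within $d_M$-distance $C\lambda^5K$ of a $K$-hub.
\end{enumerate}
\end{proposition}

Part (a) is crude, but it applies to every vertex and gets the iteration started. The next two propositions concern percolation alone.

\begin{proposition}[Long paths]\label{paths}
The probability that $\T$ contains a $q_K$-open path of length at least $\ell$ is at most $C(V/K^3)e^{-c\ell/K}$.
\end{proposition}

\begin{proposition}[Counting clusters]\label{count}
Let $K=V^{1/3}/R$.
\begin{enumerate}[(a)]
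\item With probability at least $1-e^{-R}$, there are at most $CR^3$ $K$-hubs.
\item Let $1\leq b\leq K^{1/2}$. With probability at least $1-C(R^{-3}+b^{-1})$, at least $cR^3/b$ of the $q_K$-clusters have $d_M$-diameter greater than $K/b^2$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{hubs}]
For $j\geq1$ let $K^{(j)}=2^{-j}K$, let $K^{(0)}=K$, and let $J$ be the largest index with $K^{(J)}\geq V^{1/10}$. If $R_0$ is large, then $(K^{(J)},\lambda+\log V)$ is admissible, and so is $(K^{(j)},4\lambda+4j)$ for $0\leq j<J$. We apply Proposition~\ref{step}(a) to the former pair and Proposition~\ref{step}(b) to the latter pairs. The total failure probability is at most a constant times
\[
e^{-\lambda}+\sum_{j\geq0}(2^jR)^3e^{-4\lambda-4j}\lesssim e^{-\lambda}.
\]
If there is no failure, every vertex is within distance $CV^{0.29}\lesssim K$ of a $K^{(J)}$-hub. From there it reaches a $K$-hub within a further distance of $C\sum_j(\lambda+j)^52^{-j}K\lesssim\lambda^5K$.
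\end{proof}

By Proposition~\ref{paths}, every $K$-hub has $d_M$-diameter at most $C\lambda K$, except with probability $Ce^{-\lambda}$. Together with Theorem~\ref{hubs} and Proposition~\ref{count}(a), this gives
\begin{equation}\label{cover}
\PP\big(N(C\lambda^5/R)>CR^3\big)\lesssim e^{-\lambda},
\end{equation}
for $R$ and $\lambda$ as in Theorem~\ref{hubs}.

\begin{proof}[Proof of Theorem \ref{diam}]
We may assume that $a$ is large. Since $1\leq\diam M\leq V$, we may also assume that $a\leq V^{2/3}$ in the first bound and $a\leq V^{1/3}$ in the second.

A tree that is covered by $n$ balls of radius $\rho$ has diameter at most $n(2\rho+1)$. Hence \eqref{cover}, with $R=\lambda=a^{1/1000}$, shows that $\diam M\leq C\lambda^7V^{1/3}\leq aV^{1/3}$, except with probability $Ce^{-\lambda}$. For the second bound, apply Proposition~\ref{count}(b) with $R=b=a^{1/3}$, so that $K/b^2=V^{1/3}/a$.
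\end{proof}

\begin{proof}[Proof of Theorem \ref{dim}]
The upper bound in \eqref{eq dim} follows from \eqref{cover}, with $\lambda=\log R$ and with $R$ a large multiple of $\delta^{-1}(\log\frac1\delta)^5$.

For the lower bound, apply Proposition~\ref{count}(b) with $b=(\log\frac1\delta)^2$ and $R=(5\delta b^2)^{-1}$. This gives $c\delta^{-3}b^{-7}$ disjoint subtrees of $M$, each with diameter greater than $5\delta V^{1/3}$. Root $M$, and choose a deepest vertex in each subtree. The path between two chosen vertices passes through the top vertex of one of their subtrees, so its length exceeds $2\delta V^{1/3}$. No ball in a cover contains two of them, which proves \eqref{eq dim}.

The error in \eqref{eq dim} is summable over dyadic $\delta$, and $N(\delta)\leq V\leq\delta^{-2000}$ when $\delta<V^{-1/2000}$. Tightness follows from Theorem~\ref{diam} and Gromov's compactness criterion. A limit of trees with vanishing edge lengths is a real tree. The bound \eqref{eq dim} passes to the limit, at the cost of a factor of two in the radii. The Borel--Cantelli lemma then gives the dimension.
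\end{proof}

\section{Strategy for the proof of Proposition \ref{step}}\label{sec strat}

From now on $q=q_K$, and the words \emph{cluster} and \emph{hub} mean $q$-cluster and $K$-hub. We write $\CC(x)$ for the cluster of $x$ and $\CC=\CC(0)$. For $x\notin A$, we write $\CC^A(x)$ for the cluster of $x$ in the graph with $A$ deleted. The boundary $\partial A$ is the set of edges $(y,x)$ with $y\in A$ and $x\notin A$. We run Prim's algorithm one cluster at a time.

\begin{definition}[Exploration by clusters]
Given $v\in\T$, let $A_0=D_0=\CC(v)$. If $A_{i-1}\neq\T$, let $e_i=(y_i,x_i)$ be the lightest edge of $\partial A_{i-1}$, and let
\[
D_i=\CC^{A_{i-1}}(x_i)\quad\text{and}\quad A_i=A_{i-1}\cup D_i.
\]
Let $I$ be the first index for which $D_I$ is a hub, and let $A_{-1}=\emptyset$. A set is \emph{$p$-closed} if all of its boundary edges have labels greater than $p$.
\end{definition}

Each $D_i$ is a cluster and each $e_i$ belongs to $M$. The set $A_i$ consists of the first $|A_i|$ vertices found by Prim's algorithm from $v$. Given the labels of the edges that meet $A_{i-1}$, the other labels are independent and uniform. Thus $D_i$ can be sampled as a subset of the cluster of $x_i$ in a separate copy of $\T$. This gives upper bounds on $D_i$ directly, and capacity will give the lower bounds.

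We establish four facts about the exploration, each of which fails with probability of order $e^{-\lambda}$.
\begin{enumerate}
\item The capacity of $A_{I-1}$ is at most $C\lambda K^2$.
\item If $A_0$ contains a $(K/2)$-hub, then $e_1,\dots,e_I$ have labels at most $q+C\lambda/K$.
\item In this case, $A_{I-1}$ has at most $C\lambda^3K^2$ vertices.
\item An exploration this short, with labels this low, cannot find a path longer than $C\lambda^5K$.
\end{enumerate}
No factor of $\log V$ appears in these bounds, and only about $V/K^3$ starting clusters need to be considered. This is why Theorem~\ref{diam} has no logarithmic loss.

\section{Inputs to the comparison of clusters}\label{sec inputs}

This section gives an inequality that expresses the near-additivity of capacity, and then estimates its error terms for a cluster.

Let $g$ be the Green's function of the killed walk. It is a positive definite kernel with $\sum_xg(x)=r^2$, and the Gaussian bounds for random walk give $g(x)\asymp\langle x\rangle^{2-d}$. Let $u_A(x)$ be the probability that the walk from $x$ visits $A$, counting time zero. The last-exit decomposition gives
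\begin{equation}\label{lastexit}
u_A(x)=\sum_{a\in A}g(x-a)\Es_A(a),\quad\text{and hence}\quad\capac(A)=r^{-2}\sum_xu_A(x).
\end{equation}
Define the \emph{gain}, \emph{screened mass}, and \emph{energy} of a set $D$ by
\[
\Delta(A,D)=\capac(A\cup D)-\capac(A),\qquad
\Scr_A(D)=\sum_{x\in D}u_A(x),\qquad
\En(D)=\sum_{x,y\in D}g(x-y).
\]

\begin{lemma}\label{cap}
The gain $\Delta(A,D)$ is decreasing in $A$, is increasing and subadditive in $D$, and is at most $|D|$. Moreover, $\capac(D)\gtrsim|D|^{5/7}$ and, for every $t>0$,
\begin{equation}\label{star}
|D|\leq\frac{\Delta(A,D)}{2t}+\Scr_A(D)+\frac t2\En(D).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{lastexit}, $r^2\Delta(A,D)$ is the sum, over starting points, of the probability that the walk visits $D$ but not $A$. This gives the monotonicity and subadditivity, and $\Delta(A,D)\leq\capac(D)\leq|D|$.

Since $g$ is positive definite and $g\Es_B=1$ on $B$, every function $\nu$ supported on $B$ satisfies $\capac(B)\geq2\sum_x\nu(x)-\langle\nu,g\nu\rangle$. Taking $B=A\cup D$ and $\nu=\Es_A+t\1_D$ gives \eqref{star}. Taking $A=\emptyset$ and optimizing over $t$ gives $\capac(D)\geq|D|^2/\En(D)$. Finally, $\En(D)\lesssim|D|^{1+2/d}$ and $d\geq7$.
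\end{proof}

We quote three consequences of \eqref{T}, valid for large $r$.
\begin{enumerate}
\item[(Q1)] For $p<p_c$, we have $\PP_p(0\leftrightarrow x)\leq\PP_p^{\Z^d}(0\leftrightarrow x)+C\chi(p)/V$ \cite[Theorem 1.3]{HMS23}. Here $x$ is identified with a point of $[-r/2,r/2)^d$, and the susceptibility $\chi(p)$ of $\Z^d$ satisfies $\chi(p)\lesssim(p_c-p)^{-1}$ \cite{AN84}.
\item[(Q2)] $\EE_{p_c}|\CC|\gtrsim V^{1/3}$ \cite[Corollary 1.5]{HMS23}.
\item[(Q3)] $\PP_{p_c}(|\CC|\geq k)\lesssim k^{-1/2}$. This holds on $\Z^d$ \cite{BA91}, and the cluster on $\T$ is stochastically smaller \cite[Proposition 2.1]{HH07}.
\end{enumerate}
Let $\tau(x)=\PP_q(0\leftrightarrow x)$. We use the BK inequality and the following bounds from \cite{AN84}:
\begin{gather*}
\PP_q(x,y\in\CC)\leq\sum_z\tau(z)\tau(x-z)\tau(y-z),\\
\EE|\CC|^{k+1}\leq2^kk!\,(\EE|\CC|)^{2k+1},\qquad
\tfrac{d}{dp}\EE_p|\CC|\leq\Omega(\EE_p|\CC|)^2.
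\end{gather*}

\begin{lemma}\label{cluster}
There is a constant $\theta\leq1$ such that
\begin{gather}
\tau(x)\lesssim g(x)+K/V,\qquad\EE|\CC|\asymp K,\qquad\EE\big[|\CC|\wedge k\big]\lesssim k^{1/2},\label{c1}\\
\EE|\CC|^2\lesssim K^3,\qquad\EE\big[|\CC|e^{2\theta|\CC|/K^2}\big]\lesssim K,\qquad\EE[\En(\CC)]\lesssim K.\label{c2}
\end{gather}
If $\capac(A)\leq K^{41/20}$, then
\begin{equation}\label{c3}
\EE\big[\Scr_A(\CC(x))\big]\lesssim K^{11/12},\qquad x\in\T.
\end{equation}
\end{lemma}

\begin{proof}
The upper bounds in \eqref{c1} follow from (Q1) and (Q3). The differential inequality and (Q2) give $1/\EE|\CC|\leq CV^{-1/3}+\Omega/K\lesssim1/K$. The first two bounds in \eqref{c2} follow from the moment inequality. The three-point inequality gives
\[
\frac{\EE[\En(\CC)]}{\EE|\CC|}\leq(\tau*\tau*g)(0)\lesssim(g*g*g)(0)+\frac{Kr^4}{V}+\frac{K^2r^2}{V},
\]
and each term is bounded because $d>6$ and $K\leq V^{1/3}$.

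For \eqref{c3}, let $\kappa=K^{41/20}$ and $\rho=\kappa^{1/(d-2)}$. We use $u_A\leq1$ within distance $\rho$ of $x$, and \eqref{lastexit} elsewhere. Since $\sum_{\langle y\rangle>\rho}g(y)g(y-a)\lesssim\rho^{4-d}$ for every $a$,
\[
\sum_y\tau(y-x)u_A(y)\lesssim\rho^2+\kappa\rho^{4-d}+\frac KVr^2\kappa\lesssim\kappa^{2/5}+K\kappa V^{-5/7}.
\]
Both terms are at most $K^{11/12}$, because $V\geq K^3$.
\end{proof}

Since $\CC^A(x)\subseteq\CC(x)$, the upper bounds for cluster size, energy, and screened mass also apply to $\CC^A(x)$. We will use the following consequence twice.

\begin{lemma}\label{expmom}
If $0\leq X\leq|\CC^A(x)|$ and $\EE X\leq\delta K$, then $\EE e^{\theta X/K^2}\leq1+C\delta^{1/2}/K$.
\end{lemma}

\begin{proof}
We have $\EE e^{\theta X/K^2}-1\leq K^{-2}\EE[Xe^{\theta X/K^2}]$. By Cauchy--Schwarz and \eqref{c2}, the last expectation is at most $(\delta K\cdot CK)^{1/2}$.
\end{proof}

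Lastly, we need two ways to change the percolation parameter. If $B$ is the event that some member of a given family of paths of length at most $k$ is open, then independent thinning gives
\begin{equation}\label{thin}
\PP_{p'}(B)\leq(p'/p)^k\,\PP_p(B),\qquad p\leq p'.
\end{equation}
The second is a standard change of measure; compare \cite{New86,Hut22}.

\begin{lemma}\label{tilt}
Let $\eps$ and $|p-p_c|$ be at most a small constant. Suppose that an event $B$ is decided by an algorithm that examines at most $n$ edges and may use independent randomness. Then
\[
\PP_p(B)^2\leq e^{C\eps^2n}\,\PP_{p-\eps}(B)\,\PP_{p+\eps}(B).
\]
\end{lemma}

\begin{proof}
For $s\in\{p,1-p\}$, we have $s^2\leq e^{C\eps^2}(s-\eps)(s+\eps)$. Multiplying over the examined edges proves the inequality for each possible run of the algorithm. We then sum over the runs in $B$ and average over the extra randomness, using Cauchy--Schwarz.
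\end{proof}

\section{Closed sets of large capacity}\label{sec closed}

Prim's algorithm crosses an edge heavier than $p$ only when its current set is $p$-closed. This section shows that a set of large capacity has too many chances to grow for this to be likely. Let $f(s)=1-e^{-s/K^2}$ and
\[
m(A,x)=\EE f\big(\Delta(A,\CC^A(x))\big),\qquad x\notin A.
\]
By Lemma~\ref{cap}, $m(A,x)$ is decreasing in $A$. The first result compares the clusters on the boundary of a set with unconstrained clusters. It holds for every set with capacity at most
\[
\kappa_*=\min\{K^{41/20},V/K\}.
\]

\begin{proposition}[Comparison with free clusters]\label{outflow}
There is a constant $c_*$ such that, if $\capac(S)\leq\kappa_*$, then
\[
\sum_{(y,x)\in\partial S}m(S,x)\geq\frac{2c_*}{K}\capac(S).
\]
\end{proposition}

\begin{proof}
Fix $a\in S$ and let $G=\Delta(S,\CC(a))$. Take expectations in \eqref{star}, with $t$ a small constant. Lemma~\ref{cluster} gives $\EE G\gtrsim K$ and $\EE G^2\leq\EE|\CC|^2\lesssim K^3$. For $s\in(0,1]$, we have $f(G)\geq sG/K^2-s^2G^2/K^4$. A small constant $s$ therefore gives $\EE f(G)\gtrsim1/K$.

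The set $\CC(a)\setminus S$ is a disjoint union of clusters $D$ of the graph with $S$ deleted. Since $f$ and $\Delta(S,\cdot)$ are increasing and subadditive, $f(G)\leq\sum_Df(\Delta(S,D))$. An open path from $a$ first enters $D$ through some $(y,x)\in\partial S$. Then $D=\CC^S(x)$, the edge $(y,x)$ is open, and $a$ is joined to $y$ off $D$. Given $\CC^S(x)$, the last event depends only on unexamined edges, so its probability is at most $\tau(a-y)$. Consequently,
\[
\frac1K\lesssim\EE f(G)\leq\sum_{(y,x)\in\partial S}\tau(a-y)\,m(S,x).
\]
Multiply by $\Es_S(a)$ and sum over $a$. This proves the claim, because \eqref{lastexit} and \eqref{c1} give
\[
\sum_a\Es_S(a)\tau(a-y)\lesssim u_S(y)+\frac KV\capac(S)\leq2.\qedhere
\]
\end{proof}

\begin{proposition}[Closed sets are rare]\label{closed}
Let $\sigma>0$, and let $p<1$ satisfy $p-q\geq1/(c_*K)$. Given $A_0$, the probability that some $A_i$ is $p$-closed and has $\sigma\leq\capac(A_i)\leq\kappa_*$ is at most $\exp(-c_*(p-q)\sigma/K)$.
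\end{proposition}

\begin{proof}
We generate the $p$-closed sets by a slower procedure, which starts from $A=A_0$ and has two kinds of step.
\begin{enumerate}
\item If $\partial A$ contains an untested edge, choose one such edge $(y,x)$ by a fixed rule and \emph{test} it by revealing its label. If the label is at most $p$, add $\CC^A(x)$ to $A$.
\item Otherwise, $A$ is $p$-closed and its boundary labels are known. Add $\CC^A(x)$ for the lightest $(y,x)\in\partial A$.
\end{enumerate}
When we add a cluster, we reveal only which of the edges that meet it are $q$-open. An untested boundary edge therefore has a label that is uniform on $(q,1]$.

Between consecutive $p$-closed sets, both this procedure and Prim's algorithm cross the lightest boundary edge and absorb the $p$-cluster behind it. Hence every $p$-closed $A_i$ is reached by the procedure, at a time when all of its boundary edges have been tested.

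Let $\Sigma$ be the sum of $m(A',x)$ over the tests made so far, where $A'$ is the set at the time of the test. In one test, the conditional mean of $e^{-\capac(A)/K^2}$ is multiplied by
\[
1-\frac{p-q}{1-q}\,m(A,x)\leq e^{-(p-q)m(A,x)}.
\]
In a step of the second kind, $e^{-\capac(A)/K^2}$ can only decrease. It follows that
\[
Z=\exp\big((p-q)\Sigma-\capac(A)/K^2\big)
\]
is a supermartingale that starts below $1$.

Suppose that the procedure reaches a $p$-closed set $S$ with $\sigma\leq\capac(S)\leq\kappa_*$, all of whose boundary edges have been tested. Each was tested when the current set was contained in $S$. By the monotonicity of $m$ and Proposition~\ref{outflow}, $\Sigma\geq2c_*\capac(S)/K$. The assumption on $p$ then gives $\log Z\geq c_*(p-q)\sigma/K$, and Ville's inequality completes the proof.
\end{proof}

\section{The volume absorbed before the first hub}\label{sec volume}

This section proves the first three facts of Section~\ref{sec strat}. Let $(K,\lambda)$ be admissible, and set
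\[
p_1=q+\frac1{c_*K},\qquad p_2=q+\frac{4\lambda}{c_*hK},\qquad\kappa=\frac2\theta\lambda K^2.
\]
By \eqref{adm}, if $\lambda_0$ is large, then $2\kappa\leq\kappa_*$ and $p_2-q$ is small. Also, $\kappa_*<\capac(\T)$, because $\capac(\T)=V/r^2\geq K^{15/7}$.

We first show that, at level $p_1$, the clusters that are not hubs form a subcritical system. Delete all hubs from $\T$, and let $W(v)$ be the size of the $p_1$-cluster of $v$ in what remains. We set $W(v)=0$ if $v$ lies in a hub. Let $\mathsf{G}$ be the event that $W(v)\leq\kappa$ for all $v$.

\begin{lemma}\label{nonhub}
If $h$ is a sufficiently small constant, then $\PP(\mathsf{G}^c)\lesssim(V/K^3)e^{-\lambda}$.
\end{lemma}

\begin{proof}
For $D=\CC^A(x)$, let $X=|D|\,\1\{\capac(D)<hK^2\}$. By \eqref{star}, applied with the empty set in place of $A$, if $X>hK^2/t$, then $X\leq t\En(D)$. Hence
\[
X\leq\big(|D|\wedge(hK^2/t)\big)+t\En(D).
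\]
With $t=h^{1/3}$, Lemma~\ref{cluster} gives $\EE X\lesssim h^{1/3}K$. By Lemma~\ref{expmom}, $\EE e^{\theta X/K^2}\leq1+Ch^{1/6}/K$, uniformly in $A$ and $x$.

We compute $W(v)$ by revealing $\CC(v)$ and then testing, one at a time, the edges that lead from a revealed non-hub to an unrevealed vertex. If the label is at most $p_1$, which has probability $O(1/K)$, we reveal the cluster behind the edge. Then $W(v)$ is the sum of the values of $X$ over the revealed clusters, and there are at most $\Omega W(v)$ tests.

Each test multiplies the conditional mean of $\exp(\theta\sum X/K^2)$ by at most $e^\beta$, where $\beta=C'h^{1/6}/K^2$. We fix $h\leq1$ so that $\Omega\beta\leq\theta/(2K^2)$. Stopping the supermartingale $\exp(\theta\sum X/K^2-\beta\cdot\#\text{tests})$ at the end gives
\[
\EE e^{\theta W(v)/(2K^2)}\leq\EE e^{\theta X_0/K^2}\leq1+C/K,
\]
where $X_0$ is the value of $X$ for $\CC(v)$. Markov's inequality for $e^{\theta W(v)/(2K^2)}-1$ gives $\PP(W(v)>\kappa)\lesssim e^{-\lambda}/K$. If one vertex has $W>\kappa$, then at least $\kappa\geq K^2$ vertices do, and the lemma follows.
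\end{proof}

Since hubs are needed to sustain growth at level $p_1$, and since growth at that level rarely stops, a hub must appear soon.

\begin{proposition}[Capacity before the first hub]\label{capbound}
Given $A_0$, the following holds outside an event of probability $e^{-\lambda}$. If $\mathsf{G}$ occurs, then $I<\infty$ and $\capac(A_{I-1})\leq2\kappa$.
\end{proposition}

\begin{proof}
Suppose that $\mathsf{G}$ occurs and the conclusion fails. Since $\capac(\T)>2\kappa$, there is a first $i<I$ with $\capac(A_i)>2\kappa$. Let $l\in\{-1,\dots,i-1\}$ be the largest index for which $A_l$ is $p_1$-closed.

The edges $e_{l+2},\dots,e_i$ are $p_1$-open, so they do not meet $A_l$. They join the non-hubs $D_{l+1},\dots,D_i$ into a connected set. By $\mathsf{G}$, this set has at most $\kappa$ vertices, and so $\kappa<\capac(A_l)\leq2\kappa$. By Proposition~\ref{closed}, such an $A_l$ exists with probability at most $e^{-\kappa/K^2}\leq e^{-\lambda}$.
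\end{proof}

To pass from capacity to volume, we use \eqref{star} again. It shows that most of the volume of a new cluster contributes to capacity.

\begin{proposition}[Volume before the first hub]\label{volbound}
Given $A_0$ with $\capac(A_0)\geq hK^2/4$, the following holds outside an event of probability $4e^{-\lambda}$. If $\mathsf{G}$ occurs, then $I<\infty$, the edges $e_1,\dots,e_I$ are $p_2$-open, and $|A_{I-1}|\leq C\lambda^3K^2$.
\end{proposition}

\begin{proof}
We discard the exceptional event of Proposition~\ref{capbound}, and that of Proposition~\ref{closed} with $p=p_2$ and $\sigma=hK^2/4$. Each has probability at most $e^{-\lambda}$. On $\mathsf{G}$, none of $A_0,\dots,A_{I-1}$ is then $p_2$-closed, which proves the claim about the edges.

Let $n_i$ be the number of edges that meet $A_i$ and have labels in $(q,p_2]$. Once $D_i$ is known, at most $\Omega|D_i|$ new edges are known to have labels above $q$, and these labels are independent and uniform on $(q,1]$. Thus $\exp(n_i-C_1\lambda|A_i|/K)$, $i\geq-1$, is a supermartingale for some constant $C_1$. Outside an event of probability $e^{-\lambda}$,
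\begin{equation}\label{seeds}
i\leq n_i\leq\lambda+C_1\lambda|A_i|/K,\qquad0\leq i<I.
\end{equation}

Next, let $t=t_0\lambda^{-2}$ for a small constant $t_0$, and define
\[
w_i=\Big(|D_i|-\frac{\Delta(A_{i-1},D_i)}{2t}\Big)_+.
\]
Condition on the labels of the edges that meet $A_{i-1}$, and suppose that $\capac(A_{i-1})\leq2\kappa$. By \eqref{star}, \eqref{c2}, and \eqref{c3}, the mean of $w_i$ is at most $C(tK+K^{11/12})$. This is at most $2CtK$, since $K\geq\lambda^{50}$ and $\lambda_0$ is large in terms of $t_0$. By Lemma~\ref{expmom}, the mean of $e^{\theta w_i/K^2}$ is at most $\exp(Ct^{1/2}/K)$.

We apply Ville's inequality, stopping when the capacity first exceeds $2\kappa$. Outside an event of probability $e^{-\lambda}$,
\begin{equation}\label{waste}
w_1+\dots+w_i\leq C_2\big(\lambda K^2+t^{1/2}Ki\big),\qquad0\leq i<I,
\end{equation}
where $C_2$ does not depend on $t_0$.

Let $i=I-1$, which we may assume is nonnegative. On $\mathsf{G}$, we have $|A_0|\leq\kappa$. The gains add up to at most $2\kappa$, so \eqref{seeds} and \eqref{waste} give
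\[
|A_i|\leq\kappa+\frac\kappa t+\sum_{l\leq i}w_l\leq\frac{2\kappa}t+2C_2\lambda K^2+C_1C_2t_0^{1/2}|A_i|.
\]
We choose $t_0$ so that the last coefficient is at most $\frac12$. Then $|A_i|\lesssim\lambda^3K^2$.
\end{proof}

\section{Proof of Proposition \ref{paths}}\label{sec paths}

Paths of the MST need not be geodesics of their clusters, so we must control all open paths. Let $\Gamma_p(\ell)$ be the $\PP_p$-probability that an open path of length at least $\ell$ starts at $0$. Let $\Pi(\ell)$ be the expected number of vertices joined to $0$ by a $q$-open path of length at least $\ell$.

\begin{lemma}\label{arm}
We have $\Pi(\ell)\lesssim Ke^{-c\ell/K}$ and $\Gamma_{p_c}(K)\lesssim1/K$.
\end{lemma}

\begin{proof}
A path of length at least $\ell$ can be cut into $k+1$ consecutive, possibly trivial, pieces in at least $\ell^k/k!$ ways. By the BK inequality,
\[
\Pi(\ell)\leq k!\,\ell^{-k}(\EE|\CC|)^{k+1}\leq CK(CKk/\ell)^k.
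\]
The first claim follows on taking $k=\lfloor\ell/(eCK)\rfloor$.

Suppose that an open path of length $\ell\geq10K$ starts at $0$. At least $K$ of its vertices are preceded by at least $\ell/2$ edges and followed by at least $K$ edges. By the BK inequality,
\begin{equation}\label{decay}
\Gamma_q(\ell)\leq K^{-1}\Pi(\ell/2)\Gamma_q(K)\lesssim e^{-c\ell/K}\Gamma_{p_c}(K).
\end{equation}

Let $b\geq10$. Let $B$ be the event that $|\CC|\leq K^2$ and an open path of length at least $bK$ starts at $0$. We can decide $B$ by examining $O(K^2)$ edges. Lemma~\ref{tilt} with $\eps=1/K$, followed by \eqref{decay} and \eqref{thin}, gives
\[
\PP_{p_c}(B)^2\lesssim\Gamma_q(bK)\,\Gamma_{p_c+\eps}(K)\lesssim e^{-cb}\,\Gamma_{p_c}(K)^2.
\]
With (Q3), this implies that
\[
bK\,\Gamma_{p_c}(bK)\leq Cb+Cbe^{-cb/2}\,K\,\Gamma_{p_c}(K).
\]
Fix $b$ so that $Cbe^{-cb/2}\leq\frac12$. Since $K\Gamma_{p_c}(K)\leq bK_0$ when $K\leq bK_0$, induction shows that $K\Gamma_{p_c}(K)$ is bounded.
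\end{proof}

\begin{proof}[Proof of Proposition \ref{paths}]
Since $V/K^3\geq1$, we may assume that $\ell\geq10K$. A path of length $\ell$ contains at least $K^2$ pairs of vertices that cut it into pieces of lengths at least $K$, $\ell/2$, and $K$. By the BK inequality and Lemma~\ref{arm}, the expected number of such pairs is at most
\[
V\,\Gamma_q(K)^2\,\Pi(\ell/2)\lesssim VK^{-1}e^{-c\ell/K}.
\]
Dividing by $K^2$ completes the proof.
\end{proof}

\section{Proof of Proposition \ref{step}}\label{sec step}

Part (a) needs only the bound on capacity. Part (b) combines the bound on volume with Proposition~\ref{paths}, through a change of measure.

\begin{proof}[Proof of Proposition \ref{step}]
Apply Lemma~\ref{nonhub}, and apply Proposition~\ref{capbound} to every $v$. Outside an event of probability $CVe^{-\lambda}$, Lemma~\ref{cap} gives
\[
d_M(v,D_I)\leq|A_{I-1}|\lesssim(\lambda K^2)^{7/5}
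\]
for every $v$. This proves (a).

For (b), let $\ell=C_3\lambda^5K$ for a large constant $C_3$. Call $v$ \emph{bad} if $\capac(\CC(v))\geq hK^2/4$ and the set $\CC(v)$ is at $d_M$-distance more than $\ell+2$ from every hub. Let $n=\lceil C\lambda^3K^2\rceil$ be the bound of Proposition~\ref{volbound}. Consider the edges that meet the first $n$ vertices found by Prim's algorithm from $v$, but do not meet $A_0$. Let $B$ be the event that these edges contain a $p_2$-open path of length at least $\ell$.

Condition on $A_0$ and on the labels of the edges that meet it. Write every other label as
\[
U_e=p_2W_e\quad\text{if }\omega_e=1,\qquad U_e=p_2+(1-p_2)W_e\quad\text{if }\omega_e=0,
\]
where $\omega$ is Bernoulli($p_2$) percolation and the $W_e$ are independent and uniform. With the $W_e$ as extra randomness, Prim's algorithm decides $B$ by examining at most $\Omega n$ coordinates of $\omega$. Moreover, $B$ implies that $\omega$ contains a path of length at least $\ell$. We apply Lemma~\ref{tilt} with $\eps=p_2-q\lesssim\lambda/K$, and then Proposition~\ref{paths}. The conditional probability of $B$ satisfies
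\[
\PP(B\mid\cdot\,)^2\leq e^{C\lambda^5}\cdot C(V/K^3)e^{-c\ell/K}\leq e^{-2\lambda},
\]
if $C_3$ is large, because $V/K^3\leq e^\lambda$.

Suppose that the conclusions of Proposition~\ref{volbound} hold and $B$ does not occur. The shortest path in $M$ from $A_0$ to $D_I$ is $p_2$-open, and its interior vertices lie in $A_{I-1}\setminus A_0$. Its length is therefore at most $\ell+2$, and $v$ is not bad. Hence,
\[
\PP(\mathsf{G},\ v\text{ is bad})\leq5e^{-\lambda}\,\PP\big(|\CC|\geq hK^2/4\big)\lesssim e^{-\lambda}/K.
\]
If one vertex is bad, then so are all vertices of its cluster, and there are at least $hK^2/4$ of them. By Markov's inequality and Lemma~\ref{nonhub}, a bad vertex exists with probability at most $C(V/K^3)e^{-\lambda}$.

Every $(K/2)$-hub lies in a cluster with capacity at least $hK^2/4$. By Proposition~\ref{paths}, every cluster has $d_M$-diameter at most $C\lambda K$, except with probability $C(V/K^3)e^{-\lambda}$. This proves (b).
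\end{proof}

\section{Proof of Proposition \ref{count}}\label{sec count}

Both parts are moment calculations with the estimates of Lemma~\ref{cluster}.

\begin{proof}[Proof of Proposition \ref{count}]
Let $H$ be the number of hubs, each of which has at least $k=hK^2$ vertices. By the BK inequality,
\[
\EE[H(H-1)\cdots(H-j+1)]\leq\big(V\,\PP(|\CC|\geq k)/k\big)^j\leq(CR^3)^j.
\]
Hence $\PP(H\geq j)\leq(eCR^3/j)^j$. Taking $j$ to be a large multiple of $R^3$ proves (a).

For (b), use \eqref{c1} to choose $k\asymp K^2$ such that $\EE[|\CC|;|\CC|\geq k]\geq\frac12\EE|\CC|$. Call a cluster \emph{large} if it has at least $k$ vertices. By Cauchy--Schwarz and \eqref{c2}, $\PP(|\CC|\geq k)\gtrsim1/K$.

Let $Y$ be the number of vertices in large clusters. Then $\EE Y\gtrsim V/K$, and the BK inequality gives $\operatorname{Var}Y\leq V\EE|\CC|\lesssim VK$. Thus $Y\gtrsim V/K$, except with probability $CR^{-3}$. The sum of the squares of the cluster sizes has mean $V\EE|\CC|$, so it is at most $bVK$, except with probability $C/b$. When both bounds hold, Cauchy--Schwarz shows that there are at least $Y^2/(bVK)\gtrsim R^3/b$ large clusters.

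Let $\ell=K/b^2\geq1$. The expected number of vertices joined to $0$ by a $q$-open path of length at most $\ell$ is $O(\ell)$. This is clear if $\ell<K_0$, and otherwise it follows from \eqref{thin} and \eqref{c1} at the parameter $q_\ell$. A large cluster with $d_M$-diameter at most $\ell$ contains at least $k^2$ ordered pairs that are joined by such paths. The expected number of these clusters is therefore at most $CV\ell/k^2\lesssim R^3/b^2$. By Markov's inequality, except with probability $C/b$, they are fewer than half of the large clusters counted above.
\end{proof}

\end{document}
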